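\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newenvironment{claim}[1]{\par\medskip\noindent\emph{Claim #1.}\ }{\par}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title{Spiders' webs in exponential parameter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the family $E_\kappa(z)=e^z+\kappa$. We prove that the parameters
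for which $E_\kappa$ has an attracting cycle, a parabolic cycle or a fast
escaping singular value together form a ``spider's web''. The construction
shows that every non-hyperbolic (``queer'') component of parameter space,
should one exist, is bounded. This settles a problem left open by Rempe and
Schleicher in 2009. We also prove that every parameter ray has a bounded
limit set, and that fibres are asymptotically trivial near infinity.
\end{abstract}

\maketitle

\section{Introduction}

For $\kappa\in\C$, let $E_\kappa(z):=e^z+\kappa$. The only singular value of
this map is the omitted value $\kappa$, whose orbit we denote by
\[ z_j=z_j(\kappa):=E_\kappa^j(\kappa)\qquad(j\geq0). \]
The parameter $\kappa$ is called \emph{attracting} or \emph{parabolic} if
$E_\kappa$ has a cycle of that type, and \emph{escaping} if $z_j\to\infty$.
Set $F(t):=e^t-1$. We say that $\kappa$ is \emph{fast escaping} if there is
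$t>0$ such that $|z_j|\geq F^j(t)$ for all large $j$. By
\cite[Proposition~2.3]{Rem24}, this means that $\kappa$ lies in the fast
escaping set $A(E_\kappa)$; see \cite{BR25} for background. All these notions
are invariant under $\kappa\mapsto\kappa+2\pi i$ and $\kappa\mapsto\bar\kappa$.

The connected components of the set of attracting parameters are the
\emph{hyperbolic components}. A component of the interior of the remaining set
is called \emph{non-hyperbolic}, or ``queer''. The conjecture on density of
hyperbolicity says that there are none of the latter. In the quadratic family,
such a component would at least be bounded, since it lies in the Mandelbrot
set. No such argument is available for exponential maps, where the bifurcation
locus and all hyperbolic components are unbounded \cite{BR84,EL92}.

The structure of parameter space near infinity was investigated by Rempe and
Schleicher \cite{RS09}. Their ``Squeezing Lemma'' describes the curves that
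tend to infinity without meeting indifferent parameters. They used it to prove
that the bifurcation locus is connected, and that no non-hyperbolic component
contains a curve to infinity. However, an unbounded domain need not contain
such a curve, and their work left open whether non-hyperbolic components are
bounded. As far as we know, the problem has remained open since. We solve it.

\begin{thm}[Non-hyperbolic components are bounded]\label{thm:bounded}
Every non-hyperbolic component of the exponential family is bounded. Moreover,
for every $\eps>0$ there is $R>0$ such that each non-hyperbolic component
meeting $\{\re\kappa>R\}$ has diameter at most $\eps$.
\end{thm}

Behind this result lies a structure that Rippon and Stallard \cite{RiS12}
introduced in the dynamical plane.

\begin{defn}[Spider's web]
A connected set $X\subset\C$ is a \emph{spider's web} if $\C$ is the increasing
union of a sequence of bounded simply connected domains whose boundaries lie
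in $X$.
\end{defn}

If $g$ is an exponential map with an attracting cycle, then the union of $A(g)$
and the Fatou set is a spider's web. This is due to Evdoridou and Rempe
\cite{ER18}, and was extended to other functions of finite order by Evdoridou
and Sixsmith \cite{ES21}. Rempe \cite{Rem24} showed that $A(\cosh)$ is a
spider's web, by mapping its complement continuously to a model in which the
required separation was already known. We prove an analogue in parameter
space, where a model also plays a role.

\begin{thm}[A spider's web of parameters]\label{thm:web}
The set $\X$ of parameters that are attracting, parabolic or fast escaping is a
spider's web.
\end{thm}

In fact, we obtain more precise information. Adapting a term from \cite{RS08},
we call a curve a \emph{separation line} if it tends to infinity in both
directions and consists of attracting parameters and finitely many parabolic
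ones. It \emph{separates} two points if they lie in different components of its
complement.

\begin{thm}[Separation near infinity]\label{thm:separation}
\mbox{}
\begin{enumerate}[(a)]
\item For every $\eps>0$ there is $R>0$ with the following property. Suppose
that $\kappa$ and $\tilde\kappa$ are neither attracting nor fast escaping, that
$\re\kappa\geq R$ and that $|\kappa-\tilde\kappa|\geq\eps$. Then some
separation line separates $\kappa$ from $\tilde\kappa$.
\item If a connected set $C\subset\C$ contains no attracting or parabolic
parameters, then all parameters in $C$ of sufficiently large modulus are fast
escaping.
\end{enumerate}
\end{thm}

Part (a) is an asymptotic form of ``triviality of fibres'', which is proposed
in \cite{RS08} as the analogue of local connectivity of the Mandelbrot set.
Part (b) applies to arbitrary connected sets, rather than only to curves
tending to infinity. In Section~\ref{sec:further}, we deduce from it that the
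limit set of every parameter ray is bounded. The corresponding statement for
dynamic rays is false \cite{DJ02,Rem07}.

Let us outline the argument. Our model is the exponential family itself, in
which the lines $\im\kappa\in\pi+2\pi\Z$ are separation lines. Suppose that
$\re\kappa$ is large and that $\kappa$ is neither attracting nor fast escaping.
Then the singular orbit moves rapidly to the right until some point $z_n$ is
almost vertical. We show that $z_0+\dots+z_n$ maps a region around $\kappa$
conformally onto a horizontal strip, and that in this coordinate a return map
is close to the model, uniformly in $n$. This allows us to carry two separation
lines from the model back to parameter space, where they enclose $\kappa$. As
$n\to\infty$, the enclosed regions accumulate only on fast escaping parameters,
and these close up the loops of the web, as in \cite{ER18,ES21}. In contrast to
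\cite{RS09}, no combinatorial description of parameter space is needed.

\section{Growth of the singular orbit}\label{sec:growth}

Estimates like those of this section are standard in the study of exponential
maps; compare \cite{BR84,Sch03,RS09}. We give proofs because we require
uniformity in the number of iterates. Define entire functions of $\kappa$ by
\[ w_j:=z_j-\kappa=e^{z_{j-1}},\qquad
   D_j:=(E_\kappa^j)'(\kappa)=w_1\cdots w_j,\qquad
   \mu_n:=z_0+\dots+z_n, \]
where $D_0=1$. Observe that $e^{\mu_n}=D_ne^{z_n}=D_{n+1}$. We also set
$S_n:=|D_0|+\dots+|D_n|$.

The function $(e^d-1)/d=\int_0^1e^{td}\,dt$ omits $(-\infty,0]$ on the strip
$|\im d|\leq\pi$. Let $h(d)$ be its principal logarithm there. Thus
\begin{equation}\label{eqn:h}
 e^d-1=d\,e^{h(d)}\quad\text{and}\quad|\im h(d)|<\pi .
\end{equation}
The power series shows that $|h(d)|\leq|d|$ when $|d|\leq1/2$.

\begin{prop}[Orbits near the singular value]\label{prop:linear}
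Let $\kappa\in\C$ and $N\geq1$.
\begin{enumerate}[(a)]
\item If $|d|S_{N-1}\leq1/4$, then for $0\leq j\leq N$,
\[ E_\kappa^j(\kappa+d)-z_j=D_j\,d\,e^{\eta_j},\quad\text{where }
   |\eta_j|\leq2|d|S_{N-1}\leq1/2. \]
\item If $|e^{z_N}|S_N\leq1/8$, then $\kappa$ is attracting.
\end{enumerate}
\end{prop}
\begin{proof}
The differences $\delta_j:=E_\kappa^j(\kappa+d)-z_j$ satisfy
$\delta_{j+1}=w_{j+1}(e^{\delta_j}-1)$. Set $\eta_0:=0$ and $S_{-1}:=0$.
Suppose that $j<N$ and $\delta_j=D_jde^{\eta_j}$ with
$|\eta_j|\leq2|d|S_{j-1}$. Then $|\delta_j|\leq2|D_jd|\leq1/2$, and we can take
$\eta_{j+1}:=\eta_j+h(\delta_j)$, which has modulus at most $2|d|S_j$. This
proves (a) by induction.

For (b), let $|d|\leq r:=2|e^{z_N}|$. By (a), $|\delta_N|\leq2r|D_N|\leq1/2$,
and so $|E_\kappa^{N+1}(\kappa+d)-\kappa|\leq e^{1/2}r/2<r$. Hence
$E_\kappa^{N+1}$ maps a closed disc into its interior.
\end{proof}

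For $n\geq1$, consider the growth condition
\begin{equation}\tag{$G_n$}
 \re z_j\geq|z_j|^{1/3}\qquad\text{for }0\leq j<n.
\end{equation}

\begin{prop}[Orbits that move to the right]\label{prop:growth}
There is $R_0>10$ such that the following hold whenever $\re\kappa\geq R_0$ and
$\kappa$ satisfies $(G_n)$. The limits refer to $\re\kappa\to\infty$, and are
uniform in $n$ and $j$.
\begin{enumerate}[(a)]
\item $|z_{j+1}|^{1/4}\geq\exp(|z_j|^{1/4})$ for $0\leq j<n$. Moreover,
$n+\sum_{j<n}|z_j|=o(|z_n|)$, and in particular $\mu_n/z_n\to1$.
\item $w_j\to\infty$ and $w_j/z_j\to1$ for $1\leq j\leq n$, while
$\re w_j\geq10$ for $1\leq j<n$. Also, $S_j\leq2|D_j|$ for $j\leq n$.
\item The derivatives with respect to $\kappa$ satisfy $|z_n'|\geq3^n$ and
$\mu_n'\neq0$.
\item If $\re\mu_n\leq-3$, then $\kappa$ is attracting.
\end{enumerate}
\end{prop}
\begin{proof}
Inductively, $|z_j|\geq|\kappa|$ and $|z_{j+1}|\geq\exp(|z_j|^{1/3})-|z_j|$ for
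$j<n$. This implies (a). It also gives $|z_j|\geq|\kappa|^4$ for
$1\leq j\leq n$, and (b) follows. Since $z_0'=1$ and $z_{j+1}'=w_{j+1}z_j'+1$,
we have $|z_{j+1}'|\geq3|z_j'|$ for $j<n$, which yields (c). In the situation
of (d), we have $|e^{z_n}|S_n\leq2|e^{\mu_n}|<1/8$, so
Proposition~\ref{prop:linear}(b) applies.
\end{proof}

Let $\A_0$ be the set of parameters with $\re\kappa\geq R_0$ that satisfy
$(G_n)$ for all $n$, and set $\A:=\A_0+2\pi i\Z$. For $n\geq1$, let $Q_n$ be
the closed set of parameters with $\re\kappa\geq R_0$ and $|\im\kappa|\leq\pi$
for which
\[ \re z_j\geq|z_j|^{1/2}\quad(0\leq j<n),\qquad
   \re z_n\leq|z_n|^{1/2}\qquad\text{and}\qquad\re\mu_n\geq-3. \]

\begin{prop}[Parameters with large real part]\label{prop:trichotomy}
\mbox{}
\begin{enumerate}[(a)]
\item If $\re\kappa\geq R_0$ and $|\im\kappa|\leq\pi$, then $\kappa$ is
attracting, or belongs to $\A$, or belongs to some $Q_n$.
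\item If $\kappa\in\A$, then $|z_j|\geq F^j((\re\kappa)^{1/4})$ for all large
$j$. In particular, $\kappa$ is fast escaping.
\item The set $\A$ has empty interior.
\end{enumerate}
\end{prop}
\begin{proof}
In (a), suppose that $\kappa\notin\A_0$. Then there is a least $n$ with
$\re z_n<|z_n|^{1/2}$, and $n\geq1$. By Proposition~\ref{prop:growth}(d),
$\kappa$ is attracting or lies in $Q_n$. Part (b) follows from
Proposition~\ref{prop:growth}(a).

On a disc contained in $\A_0$, every $e^{z_j}=w_{j+1}$ would have positive real
part, so $\im z_j$ would vary by less than $\pi$. The derivatives $z_j'$ would
then be bounded at the centre, contrary to Proposition~\ref{prop:growth}(c).
So the closed set $\A_0$ is nowhere dense, and (c) follows from Baire's
theorem.
\end{proof}

\section{Period doubling in the model}\label{sec:model}

The map $E_{\tau+\pi i}$ is conjugate, by a translation, to
\[ g_\tau(v):=-e^{\tau+v}. \]
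For real $\tau$, its dynamics is elementary. If $a>0$ and $\tau=a+\log a$, then
$-a$ is a fixed point of multiplier $-a$. This point is attracting for
$\tau<1$, and has multiplier $-1$ for $\tau=1$. If $s>0$ and
\[ \tau=s\coth s+\log\frac{s}{\sinh s}=1+\frac{s^2}{6}+O(s^4), \]
then the two points $-se^{\pm s}/\sinh s$ form a cycle of multiplier
\[ \Bigl(\frac{s}{\sinh s}\Bigr)^2=1-\frac{s^2}{3}+O(s^4). \]
This cycle is attracting, and every $\tau>1$ arises in this way.

Hence the lines $\im\kappa\in\pi+2\pi\Z$ are separation lines. We also note
that every $\kappa$ with $\re\kappa<-1$ is attracting, since $E_\kappa$ maps
the closed unit disc about $\kappa$ into its interior. We shall need to know
that the above bifurcation persists under perturbation.

\begin{prop}[Stability of the model line]\label{prop:model}
Let $f_\tau(v)$ be holomorphic in $(\tau,v)$ for $|\im\tau|<1$ and $v\in\C$.
If $f$ is sufficiently close to $g$ in the topology of locally uniform
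convergence, then there is $\tau_*$ such that $f_{\tau_*}$ has a fixed point of
multiplier $-1$, and $f_{\tau_*+t}$ has an attracting cycle for all real $t$
with $0<|t|\leq5$. Moreover, $\tau_*\to1$ as $f\to g$.
\end{prop}
\begin{proof}
We have $g_1(-1+u)=-1-u+O(u^2)$ and $g_1^2(-1+u)=-1+u-u^3/6+O(u^4)$. Fix a
small disc $B$ about $-1$. Let $\tau$ belong to a sufficiently small closed
disc $\Delta$ about $1$, and let $f$ be close to $g$. By Rouch\'e's theorem,
$f_\tau$ has exactly one fixed point $p$ in $B$, and $(f_\tau^2(v)-v)/(v-p)$
has exactly two zeros $q_1,q_2$ in $B$, counting multiplicities. These are
close to $-1$, so their images also lie in $B$. Set
\[ \alpha(\tau):=f_\tau'(p)\quad\text{and}\quad
   \beta(\tau):=\tfrac12\bigl((f_\tau^2)'(q_1)+(f_\tau^2)'(q_2)\bigr). \]
Both functions are holomorphic in $\tau$ and depend continuously on $f$. If
$\alpha(\tau)\neq-1$, then $\{q_1,q_2\}$ is a cycle of period two with
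multiplier $\beta(\tau)$. If $\alpha(\tau)=-1$, then $p$ is a triple fixed
point of $f_\tau^2$, so $q_1=q_2=p$ and $\beta(\tau)=1$.

For $f=g$, the formulae above give $\alpha'/\alpha=1/2$ and $\beta'/\beta=-2$
at $\tau=1$. Shrinking $\Delta$, we may therefore assume that
\[ \re(\alpha'/\alpha)>0>\re(\beta'/\beta)\quad\text{on }\Delta \]
for all $f$ close to $g$. By Hurwitz's theorem, there is $\tau_*$ with
$\alpha(\tau_*)=-1$, which tends to $1$ as $f\to g$. On the horizontal chord of
$\Delta$ through $\tau_*$, we have $|\alpha|<1$ to the left of $\tau_*$ and
$|\beta|<1$ to the right. This proves the assertion for $|t|<t_0$, where
$t_0>0$ is independent of $f$. For $t_0\leq|t|\leq5$, it follows from
compactness and the persistence of the attracting cycles of $g_{1+t}$.
\end{proof}

\section{Proof of the theorems}\label{sec:main}

All three theorems will follow from the next statement. It is essential that
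the constant $R(\eps)$ does not depend on $n$.

\begin{prop}[Enclosing a parameter]\label{prop:enclose}
For every $\eps\in(0,1)$ there is $R(\eps)\geq R_0+1$ with the following
property. If $n\geq1$, $\kappa^*\in Q_n$ and $\re\kappa^*\geq R(\eps)$, then
there is a domain $\Omega\ni\kappa^*$ such that the following hold.
\begin{enumerate}[(a)]
\item Every $\kappa\in\Omega$ satisfies $(G_n)$, as well as
\[ \re\kappa\geq\re\kappa^*-\eps,\qquad|\im(\kappa-\kappa^*)|\leq4,\qquad
   |\im(e^\kappa-e^{\kappa^*})|\leq40. \]
\item There are two disjoint separation lines in $\Omega\setminus\{\kappa^*\}$
such that the component $V(\kappa^*)$ of the complement of their union that
contains $\kappa^*$ is a subset of $\Omega$.
\end{enumerate}
\end{prop}
\begin{proof}
We mark values taken at $\kappa^*$ by an asterisk, and abbreviate $\mu:=\mu_n$.
Throughout, $\re\kappa^*$ is assumed to be large. Unless stated otherwise,
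limits refer to $\re\kappa^*\to\infty$ and are uniform in all other choices,
including that of $n$.

Set $m:=\im\mu^*$; by symmetry, we may suppose that $m\geq0$. The definition of
$Q_n$ and Proposition~\ref{prop:growth}(a) show that $\re\mu^*=o(|z_n^*|)$.
Hence
\begin{equation}\label{eqn:m}
 m/|z_n^*|\to1\quad\text{and}\quad n+\sum_{j<n}|z_j^*|=o(m).
\end{equation}
Let $\Sigma$ be the strip $\{\zeta\colon|\im\zeta-m|<30n\}$, and let $\Omega$
be the component containing $\kappa^*$ of the open set
\begin{equation}\label{eqn:Omega}
 \{\kappa\colon\re\kappa>\re\kappa^*-1,\ \ \re z_j>|z_j|^{1/3}
   \text{ for }0\leq j<n,\ \ \mu\in\Sigma\}.
\end{equation}

\begin{claim}{1}
The domain $\Omega$ satisfies (a), and $\im w_n>0$ on $\Omega$. The map
$\mu\colon\Omega\to\Sigma$ is a conformal isomorphism.
\end{claim}
\begin{proof}
On $\Omega$, the points $w_1,\dots,w_{n-1}$ lie in the right half-plane, $\mu$
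lies in the upper half-plane, and $w_n/\mu\to1$. Since $\im z_j$ is a
continuous branch of $\arg w_{j+1}$ on the connected set $\Omega$, it follows
that
\begin{equation}\label{eqn:im}
 |\im(z_j-z_j^*)|\leq4\qquad(0\leq j<n).
\end{equation}
Together with \eqref{eqn:m}, this shows that $\im w_n=(1+o(1))m>0$. It also
gives the last two inequalities in (a); use $e^\kappa=z_1-z_0$ if $n\geq2$, and
$e^\kappa=\mu-2z_0$ if $n=1$.

Next we prove, by downward induction, that
\begin{equation}\label{eqn:re}
 \re z_j\geq\re z_j^*-\eps\qquad(0\leq j<n).
\end{equation}
Since $|\mu|\geq m-30n$, we have $|z_n|\geq e^{-\eps/2}|z_n^*|$. Suppose that
$j<n$ and $|z_{j+1}|\geq e^{-\eps/2}|z_{j+1}^*|$. Then
$|w_{j+1}|\geq e^{-\eps}|w_{j+1}^*|$ by Proposition~\ref{prop:growth}(b), and
this is \eqref{eqn:re}. In view of \eqref{eqn:im}, the point $z_j$ lies within
distance $5$ of the ray $z_j^*+[0,\infty)$. So
$|z_j|\geq|z_j^*|-5\geq e^{-\eps/2}|z_j^*|$, and the induction continues.

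Every point $z$ of the ray just mentioned satisfies $\re z\geq|z|^{1/2}$.
Therefore $\re z_j\geq2|z_j|^{1/3}$ on $\Omega$, for $j<n$. So $\mu\in\Sigma$
is the only condition in \eqref{eqn:Omega} that can fail on $\partial\Omega$.
As $|\kappa|\leq|\mu|$ on $\Omega$, the map $\mu\colon\Omega\to\Sigma$ is
proper. It has no critical points by Proposition~\ref{prop:growth}(c), and
hence is a conformal isomorphism.
\end{proof}

Let $\Phi\colon\Sigma\to\Omega$ be the inverse of $\mu$. Fix an odd multiple
$\theta$ of $\pi$ with $|\theta-m|\leq20n$. We shall construct a separation
line in $\Omega$ on which
\begin{equation}\label{eqn:strip}
 |\im\mu-\theta|\leq\pi n,
\end{equation}
and along which $\re\mu$ runs from $-\infty$ to $+\infty$.

For $|\im\tau|<1$, consider the return map
\[ f_\tau(v):=E_\kappa^{n+1}(z_n+v)-z_n,\qquad\text{where }
   \kappa=\Phi(i\theta+\tau). \]
We have $E_\kappa(z_n+v)=\kappa+d$ with $d=e^{z_n+v}$. Here
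\begin{equation}\label{eqn:return}
 D_nd=e^{\mu+v}\quad\text{and}\quad|d|S_{n-1}\leq2|e^{\mu+v}|/|w_n|.
\end{equation}
Since $e^{\mu+v}=g_\tau(v)$ and $w_n\to\infty$,
Proposition~\ref{prop:linear}(a) shows that $f\to g$ locally uniformly. (For
similar rescaling arguments in rational dynamics, see \cite{McM00}.) Let
$\tau_*$ be as in Proposition~\ref{prop:model}. The first piece of our
separation line is
\[ \Phi(i\theta+\tau_*+t),\qquad-\infty<t\leq3. \]
This parameter is parabolic for $t=0$. Otherwise it is attracting, by
Proposition~\ref{prop:model} if $t\geq-5$ and by
Proposition~\ref{prop:growth}(d) if $t<-5$.

The approximation by the model holds only on compact sets, so we must continue
the curve by other means. Consider the entire functions
\[ d_j:=z_{n+1+j}-z_j\qquad(0\leq j\leq n) \]
of $\kappa$. They satisfy
\begin{equation}\label{eqn:d}
 d_0=e^{z_n}\quad\text{and}\quad d_{j+1}=w_{j+1}(e^{d_j}-1).
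\end{equation}
In the coordinate $\tau$, we have $d_n=f_\tau(0)\to-e^\tau$. This suggests
following a curve on which $d_n$ is negative. Let $T$ be the set of all
$\kappa\in\Omega$ for which $y:=-d_n$ is real, $y\geq e^4$, and
\begin{gather}
 \re d_j\geq-1\quad\text{and}\quad|\im d_j|\leq\pi\qquad(0\leq j<n),
   \label{eqn:T1}\\
 \mu=\log y+i\theta-\sum_{j<n}h(d_j).\label{eqn:T2}
\end{gather}
By \eqref{eqn:h} and \eqref{eqn:d}, the other conditions already imply that
\eqref{eqn:T2} holds modulo $2\pi i$.

\begin{claim}{2}
Every $\kappa\in T$ is attracting, and satisfies \eqref{eqn:strip} and
$1<|e^\mu|\leq ye^{y/10}$. Moreover, all inequalities in \eqref{eqn:T1} are
strict on $T$.
\end{claim}
\begin{proof}
There is an absolute constant $K$ such that $|d|\leq K|e^d-1|$ and
$|h(d)|\leq K|d|$ whenever $\re d\geq-1$ and $|\im d|\leq\pi$. So
$|d_j|\leq K|d_{j+1}|/|w_{j+1}|$ by \eqref{eqn:d}. As $w_{j+1}\to\infty$, we
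obtain
\begin{equation}\label{eqn:sum}
 |d_0|\leq|d_{n-1}|\quad\text{and}\quad
 \sum_{j<n}\bigl(|d_j|+|h(d_j)|\bigr)\leq y/10.
\end{equation}
Now \eqref{eqn:T2} gives $|e^\mu|\leq ye^{y/10}$ and, by \eqref{eqn:h}, also
\eqref{eqn:strip}. If we had $|e^\mu|\leq1$, then \eqref{eqn:return} with $v=0$
and Proposition~\ref{prop:linear}(a) would give $y\leq2$. So $|e^\mu|>1$.

For $0\leq j\leq n$, we have $D_{n+1+j}=e^\mu D_j\exp(d_0+\dots+d_{j-1})$.
Hence
\[ S_{2n+1}\leq S_n\bigl(1+|e^\mu|e^{y/10}\bigr)\leq4|D_n|\,ye^{y/5}. \]
Since $z_{2n+1}=z_n-y$ and $D_ne^{z_n}=e^\mu$, it follows that
\[ |e^{z_{2n+1}}|\,S_{2n+1}\leq4y^2e^{-7y/10}<1/8. \]
So $\kappa$ is attracting by Proposition~\ref{prop:linear}(b).

To prove strictness, write \eqref{eqn:d} in the form
\[ e^{d_j}=\frac{w_{j+1}+d_{j+1}}{w_{j+1}}. \]
If $j<n-1$, then $\re w_{j+1}\geq10$, and $d_{j+1}$ lies within distance $4$ of
$[0,\infty)$. So the numerator and the denominator both have positive real
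part, and the quotient has modulus greater than $1/2$. Thus $|\im d_j|<\pi$ and
$\re d_j>-1$.

For $j=n-1$, the quotient is $(w_n-y)/w_n$. As $\im w_n>0$, it is not a
negative real number, and so $|\im d_{n-1}|<\pi$. Finally, suppose that
$\re d_{n-1}=-1$. Then $|w_n-y|<|w_n|$, and therefore $\re w_n>0$. This gives
\[ |d_0|=e^{\re z_n}>e^{\re\kappa}>4>|d_{n-1}|, \]
in contradiction to \eqref{eqn:sum}.
\end{proof}

By Hurwitz's theorem, there is $\tau_1=4+o(1)$ with $f_{\tau_1}(0)=-e^4$. At
the parameter $\kappa_1:=\Phi(i\theta+\tau_1)$, we have $\sum_{j<n}|d_j|=o(1)$,
by \eqref{eqn:return} and Proposition~\ref{prop:linear}(a). So \eqref{eqn:T1}
holds, and the two sides of \eqref{eqn:T2} differ by $o(1)$ and hence agree.
Thus $\kappa_1\in T$. The second piece of the separation line is the image
under $\Phi$ of the segment from $i\theta+\tau_*+3$ to $i\theta+\tau_1$. It
consists of attracting parameters, because the corresponding maps $f_\tau$ are
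close to $g_4$.

\begin{claim}{3}
There is a curve in $T$ that starts at $\kappa_1$ and along which
$\re\mu\to+\infty$.
\end{claim}
\begin{proof}
Let $\gamma\colon[e^4,y_1)\to\Omega$ be a maximal lift, starting at $\kappa_1$,
of the curve $y\mapsto-y$ under the non-constant holomorphic function $d_n$.
(At a critical point, choose any continuation.) The set of $y$ with
$\gamma(y)\in T$ is closed in $[e^4,y_1)$. It is also open. Indeed,
\eqref{eqn:T1} persists by Claim~2, and then \eqref{eqn:T2} persists by
continuity, since it holds modulo $2\pi i$. Hence $\gamma$ lies in $T$.

If $y_1$ were finite, then $\mu\circ\gamma$ would stay in a compact subset of
$\Sigma$ by Claim~2. So $\gamma$ would stay in a compact subset of $\Omega$,
and could be extended. Thus $y_1=\infty$. Along $\gamma$, we have
$d_n\to\infty$, hence $\kappa\to\infty$, and hence $\mu\to\infty$. Since
$\re\mu>0$ and $\im\mu$ is bounded, the claim follows.
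\end{proof}

The three pieces form a curve that satisfies \eqref{eqn:strip}, and along which
$\re\mu$ runs from $-\infty$ to $+\infty$. Since $\mu$ is entire, both of its
ends tend to infinity. So it is a separation line.

We carry out this construction for two values $\theta_\pm$ with
$|\theta_\pm-(m\pm15n)|\leq\pi$. The images of the two lines under $\mu$ are
disjoint, and one passes above $\mu^*$ and the other below. Let $V'$ be the
component of the complement of these images that contains $\mu^*$. Then
$|\im\zeta-m|\leq22n$ on $\overline{V'}$, so $\overline{V'}\subset\Sigma$. The
set $\Phi(\overline{V'})$ is closed in $\C$, again because $\mu$ is entire.
Hence the boundary of $\Phi(V')$ lies on the two separation lines, and
$V(\kappa^*)=\Phi(V')\subset\Omega$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
We prove both statements with $\A$ in place of the set of fast escaping
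parameters. By Proposition~\ref{prop:trichotomy}(b), this is stronger.

For (a), let $\kappa=x+ia$ and $\tilde\kappa=\tilde x+i\tilde a$ be
non-attracting parameters outside $\A$ that are not separated by any separation
line. We must show that $\kappa-\tilde\kappa\to0$ as $x\to\infty$. After a
translation by an element of $2\pi i\Z$, we have $\kappa\in Q_n$ for some $n$,
and can apply Proposition~\ref{prop:enclose} with $\kappa^*=\kappa$. If
$\tilde\kappa\notin\Omega$, then the union of the two lines separates
$\tilde\kappa$ from $\kappa$. Their closures in the sphere meet only at
$\infty$, so by Janiszewski's theorem one of the lines already does so. Hence
$\tilde\kappa\in\Omega$.

In particular, $\tilde x\geq x-o(1)$. Exchanging the two parameters, we see
that $\tilde x-x\to0$. The last inequality in
Proposition~\ref{prop:enclose}(a) now gives $\sin\tilde a-\sin a\to0$. As
$\kappa$ is not attracting, Proposition~\ref{prop:growth}(d) with $n=1$ shows
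that $e^x\cos a>-2x-3$. So $\cos a\geq-o(1)$, and likewise
$\cos\tilde a\geq-o(1)$. Therefore $e^{i\tilde a}-e^{ia}\to0$. Since
$|\tilde a-a|\leq4$, we conclude that $\tilde a-a\to0$.

In (b), the set $C$ meets no separation line. By Section~\ref{sec:model}, it
lies in a horizontal strip of height $2\pi$, and in $\{\re\kappa\geq-1\}$. Fix
$\kappa'\in C$, and suppose that $\kappa^*\in C\setminus\A$ satisfies
$\re\kappa^*\geq R(1/2)$. After a translation, $\kappa^*$ lies in some $Q_n$,
and then $C\subset V(\kappa^*)$. Hence $\re\kappa^*\leq\re\kappa'+1/2$. So
$C\setminus\A$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Let $U$ be a non-hyperbolic component. Attracting parameters are dense in every
separation line, so $U$ meets no such line. Moreover, $U\setminus\A$ is dense
in $U$ by Proposition~\ref{prop:trichotomy}(c). Hence the statement about
diameters follows from the version of Theorem~\ref{thm:separation}(a) just
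proved. In particular, $\re\kappa$ is bounded from above on $U$. By
Section~\ref{sec:model}, $U$ also lies in a horizontal strip and in
$\{\re\kappa\geq-1\}$. So $U$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:web}]
Let $R\geq R(1/2)$ be an odd multiple of $\pi$, and let $P$ be the open square
$\{|\re\kappa|<R,\ |\im\kappa|<R\}$. For each $n$, cover the compact set
$Q_n\cap\{\re\kappa=R\}$ by finitely many domains $V(\kappa^*)$, with
$\kappa^*$ in this set and $\eps=1/2$. We say that these domains, and their
translates by $2\pi i\Z$, have \emph{level} $n$. By
Proposition~\ref{prop:enclose}(a), the domains of each level form a locally
finite family. Let $W$ be the union of the domains of all levels, and set
$O:=P\setminus\overline W$. Then $O$ contains the rectangle
$P':=P\cap\{\re\kappa<R-1\}$.

We claim that $\partial O\subset\X$. Let $\kappa\in\partial O$; then
$\kappa\notin W$. If $\kappa$ lies on the right side of $P$, then $\kappa\in\X$
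by Proposition~\ref{prop:trichotomy}. The other three sides lie in $\X$ by
Section~\ref{sec:model}. There remains the case where $\kappa\in\partial W$. If
$\kappa$ is on the boundary of one of our domains, then it is on a separation
line. Otherwise, it is a limit of points in domains whose levels tend to
infinity. Each $(G_n)$ is a closed condition, so
Proposition~\ref{prop:enclose}(a) shows that $\kappa\in\A\subset\X$. This
proves the claim.

Let $H_R$ be the union of the component of $O$ that contains $P'$ with its
bounded complementary components. Then $H_R$ is a bounded simply connected
domain, and $\partial H_R\subset\X$. Letting $R\to\infty$, we obtain an
increasing sequence of such domains that exhausts the plane.

It remains to show that $\X$ is connected. Each $\partial H_R$ is connected and
meets the half-plane $\{\re\kappa<-1\}\subset\X$. So these boundaries lie in a
single component $X$ of $\X$, which must contain every unbounded connected
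subset of $\X$. Every hyperbolic component is unbounded, and every parabolic
parameter is a limit of attracting ones \cite{BR84,EL92}. Every escaping
parameter lies in the closure of a parameter ray \cite{FRS08}, and each such
ray is an unbounded curve of fast escaping parameters; see \eqref{eqn:rays}
below. Hence $X$ is dense in $\X$, and thus $X=\X$.
\end{proof}

\section{Further remarks and questions}\label{sec:further}

F\"orster and Schleicher \cite{FS09} associate a \emph{parameter ray} to each
``exponentially bounded'' sequence $s$ of integers. This is a curve
$G_s\colon(t_s,\infty)\to\C$ of escaping parameters, where $t_s\geq0$, such
that
\begin{equation}\label{eqn:rays}
 \lim_{t\to\infty}G_s(t)=\infty\quad\text{and}\quad
 \lim_{j\to\infty}\frac{|z_j(G_s(t))|}{F^j(t)}=1\quad\text{for all }t>t_s.
\end{equation}
Its \emph{limit set} consists of the accumulation points of $G_s(t)$ in the
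Riemann sphere as $t\to t_s$. The limit set of a dynamic ray of an exponential
map can contain the entire ray \cite{DJ02,Rem07}. This never happens in
parameter space.

\begin{thm}[Limit sets of parameter rays]
The limit set of every parameter ray is a compact subset of $\C$.
\end{thm}
\begin{proof}
Fix $t_0>t_s$ and set $C:=G_s((t_s,t_0])$. An attracting or parabolic cycle
attracts the singular value, so $C$ contains no attracting or parabolic
parameters. By the proof of Theorem~\ref{thm:separation}(b), the set
$C\setminus\A$ is bounded and $C$ lies in a horizontal strip. If
$\kappa\in C\cap\A$, then $R_0\leq\re\kappa\leq t_0^4$ by \eqref{eqn:rays} and
Proposition~\ref{prop:trichotomy}(b). So $C$ is bounded.
\end{proof}

Our results do not rule out the existence of non-hyperbolic components. Nor do
they show that parameter rays land, that is, that their limit sets are single
points. The following would be a step towards the latter.

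\begin{question}
Is the limit set of a parameter ray always disjoint from all parameter rays?
\end{question}

The loops in the proof of Theorem~\ref{thm:web} are built from pieces of
separation lines and from their limit points in $\A$. We have not determined
their topology.

\begin{question}
Is every bounded set of parameters surrounded by a Jordan curve in $\X$?
\end{question}

\end{document}
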